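\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\title[Charged scalar fields on Kerr--Newman]{Mode stability and late-time tails for charged scalar fields on subextremal Kerr--Newman spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ch}{\mathbf{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\scri}{\mathcal{I}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\Umod}{U_{\mathrm{mod}}}
\renewcommand{\Im}{\operatorname{Im}}
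\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We study a massless scalar field of arbitrary electric charge outside an arbitrary subextremal Kerr--Newman black hole. We prove that it has no growing modes and no modes of nonzero real frequency. For smooth compactly supported sources, with no symmetry assumption, we then find the leading late-time behavior of the solution and of its radiation field. This proves the decay law of Hod and Piran in the full subextremal range. Even without rotation, mode stability was known only for small coupling or near extremality.

As in work of Baskin, Booth, and Gell-Redman on the Dirac--Coulomb system, the exponents come from a dilation-invariant Coulomb problem at infinity that is solved by hypergeometric functions. The main new ingredient is a monotonicity formula for Whiting's transform along complex rays.
\end{abstract}

\maketitle

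\section{Introduction}
\label{sec:intro}

We determine the late-time behavior of a massless charged scalar field on the exterior of a subextremal Kerr--Newman black hole. No smallness is imposed on the rotation, on the charge of the black hole, or on the charge of the field. Far away, the field sees a Coulomb potential, which scales like a derivative and dictates the rate of decay. Close to the black hole, the field can extract both rotational and electrostatic energy. There is therefore no coercive conserved energy, and part of the problem is to show that solutions do not grow.

Let $M>0$, $a$, and $Q$ be the mass, specific angular momentum, and charge of the black hole, with $a^2+Q^2<M^2$. Let $q$ be the charge of the field and put
\[
  \ch=qQ.
\]
In Boyer--Lindquist coordinates, with $\Delta=r^2-2Mr+a^2+Q^2=(r-r_+)(r-r_-)$ and $r>r_+>r_-$, the charged wave operator is a positive multiple of
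\begin{equation}
  \label{eq:P}
  P=\partial_r\Delta\partial_r-\frac{\big((r^2+a^2)\partial_t+a\partial_\phi+i\ch r\big)^2}{\Delta}
  +\frac{1}{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta
  +\Big(a\sin\theta\,\partial_t+\frac{\partial_\phi}{\sin\theta}\Big)^2 .
\end{equation}
Section~\ref{sec:equation} defines the tortoise coordinate $r_*$, the ingoing coordinates $v=t+r_*$ and $\phi_*$, and a change of gauge $\psi\mapsto\psi_*$, with $|\psi_*|=|\psi|$, which makes $P$ smooth at the future event horizon. We call $f$ a \emph{test source} if $f_*\in C_c^\infty(\R_v\times[r_+,\infty)\times\sph)$. Its support may meet the horizon.

\begin{theorem}
  \label{thm:rates}
  Suppose $a^2+Q^2<M^2$ and $\ch\neq0$. Let $\psi$ be the forward solution of $P\psi=f$, where $f$ is a test source. Then the radiation field
  \[
    \cR[\psi](s,\theta,\phi)=\lim_{r\to\infty}r^{1+i\ch}\psi(s+r_*,r,\theta,\phi)
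  \]
  exists. For every $r_1>r_+$, the following upper bounds hold, up to constant factors, as $v\to\infty$ and $s\to\infty$:
  \[
    \renewcommand{\arraystretch}{1.4}
    \begin{array}{c|c|c}
      & \sup_{r_+\le r\le r_1,\,\sph}|\psi_*(v,\cdot)| & \sup_{\sph}|\cR[\psi](s,\cdot)|\\ \hline
      0<|\ch|<\frac12 & v^{-1-\sqrt{1-4\ch^2}} & s^{-\frac12-\frac12\sqrt{1-4\ch^2}}\\
      |\ch|=\frac12 & v^{-1}(\log v)^{-2} & s^{-1/2}(\log s)^{-1}\\
      |\ch|>\frac12 & v^{-1} & s^{-1/2}
    \end{array}
  \]
  For $f$ outside a subspace of codimension one, these $O(\cdot)$ bounds cannot be replaced by $o(\cdot)$.
\end{theorem}

Theorem~\ref{thm:rates} follows from a description of the leading terms. Complex conjugation reverses the sign of $\ch$, so we may take $\ch>0$. Set $D=r_+-r_-$ and
\[
  \beta_\ell=\sqrt{(\ell+\tfrac12)^2-\ch^2}\in[0,\infty)\cup i(0,\infty),\qquad
  b=\Re\beta_0,\qquad \ell_\ch=\max\big(0,\lfloor\ch-\tfrac12\rfloor\big).
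\]
Let $Y_{\ell m}$ denote the spherical harmonics. The separated stationary solutions that are smooth at the horizon are $\psi_*=u_{\ell m}Y_{\ell m}$, where
\begin{equation}
  \label{eq:ulm}
  u_{\ell m}={}_2F_1\Big(\tfrac12+i\ch+\beta_\ell,\ \tfrac12+i\ch-\beta_\ell;\ 1+\tfrac{2i(am+\ch r_+)}{D};\ -\tfrac{r-r_+}{D}\Big).
\end{equation}

\begin{theorem}
  \label{thm:tails}
  In the setting of Theorem~\ref{thm:rates}, with $\ch>0$, there is $\delta>0$ such that
  \begin{align*}
    \psi_*&=\sum_{\ell\le\ell_\ch}\sum_{|m|\le\ell}I_{\ell m}[f]\,T_{\ell m}(v)\,u_{\ell m}(r)Y_{\ell m}(\theta,\phi_*)+O(v^{-1-2b-\delta}),\\
    \cR[\psi]&=\sum_{\ell\le\ell_\ch}\sum_{|m|\le\ell}I_{\ell m}[f]\,T^\scri_{\ell m}(s)\,Y_{\ell m}(\theta,\phi)+O(s^{-\frac12-b-\delta}),
  \end{align*}
  uniformly in the angles and in $r_+\le r\le r_1$. Here $I_{\ell m}$ is the nonzero linear functional~\eqref{eq:I}. With $\beta=\beta_\ell$, and up to nonzero constant factors, the profiles are as follows.
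  \begin{enumerate}
  \item If $0<\beta<\frac12$, then $T_{\ell m}=v^{-1-2\beta}$ and $T^\scri_{\ell m}=s^{-\frac12+i\ch-\beta}$.
  \item If $\beta=0$, then
  \[
    T_{\ell m}=\frac{1+O(1/\log v)}{v(\log v)^2},\qquad T^\scri_{\ell m}=s^{-\frac12+i\ch}\,\frac{1+O(1/\log s)}{\log s}.
  \]
  \item If $\beta\in i(0,\infty)$, then
  \[
    T_{\ell m}=\frac1v\sum_{n\ge1}\frac{\Theta^n(2D/v)^{2n\beta}}{\Gamma(-2n\beta)},\qquad
    T^\scri_{\ell m}=s^{-\frac12+i\ch-\beta}\sum_{n\ge0}\frac{\Theta^n(2D/s)^{2n\beta}}{\Gamma(\frac12+i\ch-(2n+1)\beta)}.
  \]
  The constant $\Theta=\Theta_{\ell m}\ne0$ is given by~\eqref{eq:Theta}, and both series converge absolutely.
  \end{enumerate}
\end{theorem}

Both theorems rest on the following result.

\begin{theorem}[Mode stability]
  \label{thm:modes}
  Suppose $a^2+Q^2<M^2$ and $\ch\in\R$. If $\Im\omega\ge0$ and $\omega\ne0$, then $P\psi=0$ has no nonzero solution $\psi=e^{-i\omega t+im\phi}S(\theta)R(r)$ for which $\psi_*$ is smooth on $\{r\ge r_+\}$ and $R$ is outgoing at infinity.
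\end{theorem}

The exponents in Theorem~\ref{thm:rates} were predicted for $a=0$ by Hod and Piran~\cite{HP}. Konoplya and Zhidenko~\cite{KZ} studied tails and stability on Kerr--Newman numerically. Van de Moortel~\cite{VdM} proved decay for the spherically symmetric Maxwell--charged scalar field system with small charge on Reissner--Nordstr\"om.

The closest earlier work is that of Gajic~\cite{G1,G2}, who treats $a=0$. He obtains profiles of the form in Theorem~\ref{thm:tails}, including the series, when $|\ch|$ is small or the black hole is nearly extremal. In the remaining range his results assume mode stability on the real axis, which he records as an open problem~\cite[Remark~1.4]{G1}. Theorem~\ref{thm:modes} solves that problem and extends the answer to rotating black holes. We know of no earlier proof of the tails when $a\ne0$. Gajic also treats the extremal case and proves weighted energy estimates; we do neither.

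For neutral fields on Kerr, mode stability is due to Whiting~\cite{Wh} in the upper half-plane and to Shlapentokh-Rothman~\cite{SR} on the real axis. Civin~\cite{Ci} extended it to Kerr--Newman. See~\cite{AMPW,CT,PV} for other approaches, and~\cite{Hi2} for gravito-electromagnetic perturbations of Kerr--Newman. Whiting's transform removes rotational superradiance. When $\ch>0$, however, the transformed equation is still superradiant for $0<\omega<\ch/2M$, and accordingly only a restricted range of frequencies is treated in~\cite[Appendix~B]{G1}. Our observation is that the flux of the transformed solution is monotone along a suitable complex ray. The use of Green's identity on complex paths goes back to Hille~\cite{Hille}, and appears in Shin's work on $\mathcal{PT}$-symmetric oscillators~\cite{Sh}.

The mechanism behind Theorem~\ref{thm:tails} resembles that in the paper of Baskin, Booth, and Gell-Redman on the massless Dirac--Coulomb system~\cite{BBG}, which builds on~\cite{BVW} and is continued in~\cite{BGM}. There the Coulomb term is kept as part of a dilation-invariant operator, the radiation field is normalized by $r^{1+i\ch}$, and the exponents are found as poles of a Mellin transform by a hypergeometric calculation. Our operator is invariant under dilations only asymptotically, so we solve a Coulomb model after a Fourier transform in time and then match the model to the black hole. Hintz~\cite{Hi1} gives a general theory of such matching for nontrapping problems without horizons. At high frequencies we use the observation that superradiant frequencies are not trapped, as in the work of Dafermos, Rodnianski, and Shlapentokh-Rothman~\cite{DRS}.

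\subsection{Notation}

After reflecting $\phi$ we assume $a\ge0$. The letters $C$ and $c$ denote large and small positive constants that do not depend on the frequencies. In the radial variable $z>0$ we write $\tau=\log z$ and
\[
  \dot U=z\partial_zU,\qquad [U,X]=U\dot X-\dot UX,\qquad |U|_z=|U(z)|+|\dot U(z)|.
\]
The number $\ch$ is any real number through Section~\ref{sec:high}, and is positive afterwards.

\subsection{Outline of proof}

\subsubsection*{Set-up}
Separation of variables leads to a radial equation with parameters $(\omega,m,\lambda)$. We let $\lambda$ range over a set containing the numerical range of the angular operator. This lets us avoid the spectral theory of that operator when it is far from self-adjoint.

\subsubsection*{Mode stability}
We apply Whiting's transform to a hypothetical mode and restrict it to one of three rays. On that ray the flux is monotone in a direction incompatible with its limits at the two ends.

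\subsubsection*{High frequencies}
Since the source is smooth, polynomial bounds on the Green function suffice. They follow from two facts: the potential has a single barrier, and this barrier is thick whenever there is superradiance.

\subsubsection*{The model at infinity}
As $\omega\to0$, the outgoing solution is approximated by a solution of the Coulomb problem. Matching it to the stationary solutions gives the singular part of the Green function.

\subsubsection*{Identification of the tails}
Mode stability allows us to write the forward solution as a Fourier integral over real frequencies. The singularity at $\omega=0$ then produces the profiles.

\subsection{Structure of the paper}

Section~\ref{sec:equation} introduces the radial equation, and Section~\ref{sec:prelim} collects elementary estimates. Theorem~\ref{thm:modes} is proved in Section~\ref{sec:modes}, which depends only on Section~\ref{sec:equation}. Sections~\ref{sec:high} and~\ref{sec:low} treat high and low frequencies. Section~\ref{sec:forward} represents the forward solution, and Section~\ref{sec:tails} proves Theorems~\ref{thm:rates} and~\ref{thm:tails}.

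\section{The charged wave equation}
\label{sec:equation}

\subsection{Notation}

With $\varrho^2=r^2+a^2\cos^2\theta$, the Kerr--Newman metric and potential are
\[
  -\frac{\Delta}{\varrho^2}(dt-a\sin^2\theta\,d\phi)^2+\frac{\sin^2\theta}{\varrho^2}\big((r^2+a^2)d\phi-a\,dt\big)^2+\varrho^2\Big(\frac{dr^2}{\Delta}+d\theta^2\Big)
\]
and $\mathcal A=-Qr\varrho^{-2}(dt-a\sin^2\theta\,d\phi)$. The operator~\eqref{eq:P} is $\varrho^2(\nabla-iq\mathcal A)^\alpha(\nabla-iq\mathcal A)_\alpha$. Put $z=(r-r_+)/D$ and
\begin{gather*}
  r_*=Dz+\frac{(r_+^2+a^2)\log z-(r_-^2+a^2)\log(1+z)}{D},\\
  r_\sharp=\frac aD\log\frac z{1+z},\qquad r_\flat=\frac{r_+\log z-r_-\log(1+z)}{D}.
\end{gather*}
These are primitives of $(r^2+a^2)/\Delta$, $a/\Delta$, and $r/\Delta$. We define
\[
  v=t+r_*,\qquad\phi_*=\phi+r_\sharp,\qquad\psi_*=e^{-i\ch r_\flat}\psi .
\]

A test source is supported in $\{t\ge t_0\}$ for some $t_0$. The exterior is globally hyperbolic, and the level sets of $t$ are Cauchy surfaces. Hence $P\psi=f$ has exactly one distributional solution supported in $\{t\ge t_0\}$, and it is smooth~\cite[Chapter~3]{BGP}. This is the \emph{forward solution}. Initial value problems with smooth compactly supported data reduce to this setting by a cutoff in time. We fix $z_*\ge2$ such that $z\le z_*$ on the support of $f$ and on $\{r\le r_1\}$.

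\subsection{Separation of variables}

On functions proportional to $e^{-i\omega t+im\phi}$, the operator $P$ acts as $\partial_r\Delta\partial_r+K^2/\Delta-\Lambda_m(\omega)$, where
\[
  K=\omega(r^2+a^2)-am-\ch r,\qquad \Lambda_m(\omega)=-\Delta_{\sph}-2am\omega+a^2\omega^2\sin^2\theta .
\]
We regard $\Lambda_m(\omega)$ as an operator on the functions in $L^2(\sph)$ with azimuthal number $m$.

\begin{definition}
  A triple $(\omega,m,\lambda)\in\C\times\mathbb Z\times\C$ is \emph{admissible} if
  \begin{equation}
    \label{eq:adm}
    \lambda=A-2am\omega+a^2\sigma\omega^2\quad\text{with}\quad 0\le\sigma\le1,\quad A\ge0,\quad \sigma A\ge m^2 .
  \end{equation}
\end{definition}

Every $\lambda$ in the numerical range of $\Lambda_m(\omega)$ gives an admissible triple. Indeed, for a unit vector $S$ take $A=\|\nabla S\|^2\ge m^2\|S/\sin\theta\|^2$ and $\sigma=\|S\sin\theta\|^2$, and use the Cauchy--Schwarz inequality. For a real admissible triple with $\sigma>0$ we have $\lambda\ge(|m|/\sqrt\sigma-a|\omega|\sqrt\sigma)^2$. Thus all real admissible triples satisfy
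\begin{equation}
  \label{eq:mbound}
  \lambda\ge0,\qquad |m|\le a|\omega|+\sqrt\lambda .
\end{equation}

Set
\begin{gather*}
  w=D\omega,\qquad k_\pm=K(r_\pm)/D,\qquad \mu=k_+-k_-=2M\omega-\ch,\qquad \nu=k_++k_-,\\
  K_c=\tfrac12D\nu=M\mu-Q^2\omega-am,\qquad \kappa(z)=K/D=k_++\mu z+wz(1+z).
\end{gather*}
The radial equation is
\begin{equation}
  \label{eq:radial}
  \big(z(1+z)R'\big)'+\Big(\frac{\kappa^2}{z(1+z)}-\lambda\Big)R=0 .
\end{equation}
In terms of $U=\sqrt{1+z}\,R$ it reads
\begin{equation}
  \label{eq:U}
  \ddot U=VU,\qquad V=V_0+\frac14-\frac1{4(1+z)^2},\qquad V_0=\frac{\lambda z(1+z)-\kappa^2}{(1+z)^2}.
\end{equation}
The function
\[
  \Phi=wz+k_+\log z-k_-\log(1+z)=\omega r_*-mr_\sharp-\ch r_\flat
\]
is a primitive of $\kappa/(z(1+z))$. The substitution $R=e^{\pm i\Phi}h$ turns~\eqref{eq:radial} into
\begin{equation}
  \label{eq:gauge}
  \big(z(1+z)h'\big)'\pm2i\kappa h'\pm i\kappa'h-\lambda h=0 .
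\end{equation}

The classical theory of singular points~\cite[Chapters~5 and~7]{Ol} provides two solutions of~\eqref{eq:radial} on $\C\setminus(-\infty,0]$, both holomorphic in $(\omega,\lambda)$.
\begin{itemize}
\item For $\Im k_+>-\frac12$, the \emph{horizon solution} is $R_H=e^{-i\Phi}u$, with $u$ holomorphic at $0$ and $u(0)=1$.
\item For $\omega\ne0$ and $-\frac\pi2<\arg\omega<\frac{3\pi}2$, the \emph{outgoing solution} is $R_\infty=e^{i\Phi}h$, where $h$ has a differentiable asymptotic expansion $z^{-1}+O(z^{-2})$ as $z\to\infty$ in closed subsectors of $-\pi<\arg(wz)<2\pi$.
\end{itemize}
We put $W=[U_H,U_\infty]$. A mode as in Theorem~\ref{thm:modes} has $R$ proportional to both $R_H$ and $R_\infty$. It therefore gives an admissible triple with $W=0$.

\subsection{The Green function and the radiation field}

When $W\ne0$, define
\[
  G(z,z')=e^{i\Phi(z)-i\Phi(z')}\frac{R_H(\min(z,z'))R_\infty(\max(z,z'))}{W},\qquad
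  J(z')=\frac{e^{-i\Phi(z')}R_H(z')}{W}.
\]
The kernel $G$ is the Green function of~\eqref{eq:radial} in the ingoing coordinates and gauge. It extends continuously to $z=0$. For real $\omega\neq0$,
\begin{equation}
  \label{eq:limit}
  z^{1+i\ch}e^{-i\omega r_*}R_\infty(z)\to1\qquad(z\to\infty),
\end{equation}
so $J$ is the kernel that produces the radiation field. We measure these objects by
\[
  \|G\|=\sup_{0<z,z'\le z_*}\sqrt{z'}\,|G(z,z')|,\qquad \|J\|=\sup_{0<z'\le z_*}\sqrt{z'}\,|J(z')|,\qquad \cM=\|J\|\sup_{z\ge z_*}z|R_\infty(z)|.
\]
The quantity $\cM$ is used only to justify the limit defining $\cR[\psi]$.

\section{Analytic preliminaries}
\label{sec:prelim}

\subsection{Growth of solutions}

For a real function $V_0$ put $S(z,z')=\big|\int_z^{z'}\sqrt{\max(V_0,0)}\,d\tau\big|$.

\begin{lemma}
  \label{lem:transfer}
  Let $B\ge2$. On an interval of $\tau$-length at most $\log B$, let $V_0$ be real and $C^1$, with $|V_0|\le B$ and at most $n$ intervals of monotonicity. Suppose $\ddot U=VU$ with $|V-V_0|\le1$. Then the following hold with $C=C(n)$.
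  \begin{enumerate}
  \item $|U|_z\le B^Ce^{S(z,z')}|U|_{z'}$ for all $z,z'$.
  \item Suppose that $U$ and $V$ are real, that $V\ge V_0\ge0$ between $z'$ and $z$, and that $(z-z')U(z')\dot U(z')\ge0$. Then $|U|_z\ge B^{-C}e^{S(z,z')}|U|_{z'}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\rho=(1+|V_0|)^{1/2}$. The total variation of $\log\rho$ is at most $C\log B$. For $E=\rho^2|U|^2+|\dot U|^2$ we have
  \begin{equation}
    \label{eq:energy}
    |\dot E|\le\big(2|\dot\rho|/\rho+|V+\rho^2|/\rho\big)E ,
  \end{equation}
  and $|V+\rho^2|/\rho\le2+2\sqrt{\max(V_0,0)}$. This gives (1). For (2) we may assume $z>z'$ and $U,\dot U\ge0$ at $z'$. These signs persist, and $F=\rho U+\dot U$ satisfies $\dot F\ge(\rho-1-|\dot\rho|/\rho)F$.
\end{proof}

The function $V_0$ in~\eqref{eq:U} is rational of bounded degree, so we can take $n$ independent of the parameters.

\subsection{The two ends}

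In this subsection and the next, $(\omega_0,m,\lambda_0)$ is real, $N$ is large, and
\[
  |\omega_0|+|m|+|\lambda_0|^{1/2}\le N,\qquad z_-=N^{-5}.
\]

\begin{lemma}
  \label{lem:ends}
  Let $|\omega-\omega_0|+|\lambda-\lambda_0|\le N^{-2}$.
  \begin{enumerate}
  \item For $0<z\le z_-$, and with $V_1=\lambda+\frac12-2k_+(w-k_-)$,
  \[
    U_H=z^{-ik_+}(1+O(N^2z)),\qquad \frac{\dot U_H}{U_H}=-ik_++\frac{V_1z}{1-2ik_+}+O(N^4z^2).
  \]
  On this interval every solution satisfies $|U|_z\le CNz^{-1/4}|U|_{z_-}$.
  \item If also $|\omega-\omega_0|<|\omega_0|/10$, then for $z\ge N^3/|\omega_0|$ we have $U_\infty=e^{iwz}z^{-1/2+i\mu}g$ with $|g-1|+|\dot g|\le C/N$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Near $0$ we have $V=-k_+^2+V_1z+O(N^2z^2)$. Writing $U_H=z^{-ik_+}g$, we get
  \[
    \dot g(z)=\int_0^z(z'/z)^{-2ik_+}(V+k_+^2)g\,\frac{dz'}{z'},\qquad g(0)=1 .
  \]
  Since $\Im k_+=O(N^{-2})$, iteration gives the two expansions. The bound on a general solution follows from~\eqref{eq:energy} with the constant $\rho^2=(\Re k_+)^2+\frac1{16}$, for which $|V+\rho^2|/\rho\le\frac12$.

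  For $|z|\ge2$ we have $V=-w^2z^2-2w\mu z+O(N^2)$. With $E=e^{iwz}z^{i\mu}$, the function $g$ in (2) therefore satisfies $(E^2g')'=O(N^2z^{-2})E^2g$. Consider the ray $z+it\operatorname{sgn}\omega_0$, $t\ge0$. Along it, $\partial_t\log|E^2|\le-D|\omega_0|$. Integrating once from infinity bounds $|g'|$ by $CN^2|\omega_0|^{-1}(z^2+t^2)^{-1}\sup|g|$. A second integration gives $|g-1|\le CN^2(|\omega_0|z)^{-1}\sup|g|$, and (2) follows.
\end{proof}

\subsection{From Wronskians to kernels}

Fix $p>0$ and $z_+$ with $z_*\le z_+\le N^p$. For $\xi\in\C^2$ let $U_\xi$ be the solution of~\eqref{eq:U} with $(U_\xi,\dot U_\xi)=\xi$ at $z_+$. Define $G_\xi$ and $J_\xi$ like $G$ and $J$, with $U_\xi$ in place of $U_\infty$. Let $S=S(z_-,z_+)$, computed from $V_0$ at $(\omega_0,m,\lambda_0)$.

\begin{lemma}
  \label{lem:kernels}
  Suppose that $|\xi_0|\le N^p$ and that $|[U_H,U_{\xi_0}]|\ge N^{-p}e^S$ at $(\omega_0,\lambda_0)$. Then there is $C=C(p)$ such that $G_\xi$ and $J_\xi$ are holomorphic for $(\omega,\lambda,\xi)$ within $N^{-C}$ of $(\omega_0,\lambda_0,\xi_0)$, and there
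  \[
    \|G_\xi\|+\|J_\xi\|\Big(1+\sup_{z_*\le z\le z_+}|U_\xi(z)|\Big)\le N^C .
  \]
\end{lemma}

\begin{proof}
  On a ball of radius $N^{-C}$, the potential differs by at most $1$ on $[z_-,z_+]$ from the function $V_0$ at the center. Lemmas~\ref{lem:transfer} and~\ref{lem:ends} give
  \[
    |U_H|_z\le N^Ce^{S(z_-,z)},\qquad |U_\xi|_z\le N^Ce^{S(z,z_+)},\qquad |[U_H,U_\xi]|\le N^Ce^S .
  \]
  By Cauchy's estimates, $|[U_H,U_\xi]|\ge\frac12N^{-p}e^S$ on a ball of radius $N^{-C'}$. In each quantity to be estimated, $U_H$ is evaluated to the left of $U_\xi$, so the exponential factors in the numerator total at most $e^S$. For arguments below $z_-$ we use Lemma~\ref{lem:ends}(1) and $|e^{\pm i\Phi}|\le Cz^{-1/12}$. This costs at most a factor $N^C(z')^{-1/2}$.
\end{proof}

\subsection{Fourier transforms}

Write $\check E(t)=\frac1{2\pi}\int e^{-i\omega t}E(\omega)\,d\omega$. We say that $E=O_*(|\omega|^\gamma)$ if $|(\omega\partial_\omega)^jE|\le C_j|\omega|^\gamma$ for all $j$.

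\begin{lemma}
  \label{lem:fourier}
  Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and let $t\to+\infty$.
  \begin{enumerate}
  \item If $E=O_*(|\omega|^\gamma)$ on the support of $\chi$, with $\gamma>-1$, then $(\chi E)^\vee=O(t^{-1-\gamma})$.
  \item If $E=O_*(|\omega|^\gamma)$ on $\R\setminus\{0\}$, then $((1-\chi)E)^\vee=O(t^{-\infty})$.
  \item If $\Re\alpha>-1$, then $((-i\omega)^\alpha)^\vee=t^{-1-\alpha}/\Gamma(-\alpha)$ for $t>0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  After integration by parts, a smooth dyadic piece with $|\omega|\sim2^k$ contributes $O(2^{k(1+\gamma)}(1+2^kt)^{-j})$ for every $j$. Summing gives (1) and (2). Part (3) is Euler's integral for $\Gamma$ when $\Re\alpha<0$, and follows in general by analytic continuation.
\end{proof}

\section{Mode stability}
\label{sec:modes}

Theorem~\ref{thm:modes} is a special case of the following statement.

\begin{theorem}
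  \label{thm:W}
  If $(\omega,m,\lambda)$ is admissible, $\Im\omega\ge0$, and $\omega\ne0$, then $W\ne0$.
\end{theorem}

Complex conjugation corresponds to the substitution
\begin{equation}
  \label{eq:conj}
  (\omega,m,\lambda,\ch)\mapsto(-\bar\omega,-m,\bar\lambda,-\ch),
\end{equation}
which preserves admissibility. We may therefore assume that $\alpha=\arg\omega\in[0,\frac\pi2]$. Note that
\begin{equation}
  \label{eq:imag}
  \Im k_+\ge0,\qquad\Im\mu=2M\Im\omega,\qquad\Im K_c=(2M^2-Q^2)\Im\omega .
\end{equation}

\subsection{The transformed equation}

The next lemma is a form of Whiting's transform~\cite{Wh}.

\begin{lemma}
  \label{lem:whiting}
  If $W=0$, then the equation
  \begin{equation}
    \label{eq:whiting}
    \big(y(1+y)\tR'\big)'+\Big(w^2y(1+y)+4\omega K_c(1+y)+\mu^2\frac{1+y}{y}-\lambda\Big)\tR=0
  \end{equation}
  has a solution in the sector $-\alpha\le\arg y\le\frac12(\pi-\alpha)$ such that $y^{i\mu}\tR$ is holomorphic at $0$ and, as $y\to\infty$ in the sector,
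  \[
    \tR=c_\infty e^{iwy}y^{-1+i\nu}(1+O(1/y)),\qquad \tR'/\tR=iw+O(1/y),\qquad c_\infty\ne0 .
  \]
\end{lemma}

\begin{proof}
  Let $h=e^{-i\Phi}R_H$. It solves~\eqref{eq:gauge} with the upper signs. Near $0$ it is $z^{-2ik_+}$ times a holomorphic function with value $1$ at $0$. Since $W=0$, both $h$ and $h'$ are bounded at infinity on the ray $\arg z=\frac\pi8$. Define
  \[
    H(y)=\int_0^{\infty e^{i\pi/8}}e^{xz}h(z)\,dz,\qquad x=2iw(1+y).
  \]
  This is holomorphic for $-\frac\pi8<\arg(w(1+y))<\frac{7\pi}8$. That region contains $y=0$ and the stated sector, on which $0\le\arg(w(1+y))\le\frac{3\pi}4$.

  Multiply~\eqref{eq:gauge} by $e^{xz}$ and integrate by parts. The boundary term is
  \[
    e^{xz}\big(z(1+z)(h'-xh)+2i\kappa h\big),
  \]
  and it vanishes at both ends because $\kappa(0)=k_+$ and $\Im k_+\ge0$. We obtain
  \[
    x(x-2iw)H_{xx}+\big(x^2+2x-2ix(\mu+w)-2iw\big)H_x+\big(x(1-2ik_+)-i(\mu+w)-\lambda\big)H=0 .
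  \]
  In the variable $y$, and with $\tilde\kappa=(1+y)(wy-\mu)$, this is
  \[
    \big(y(1+y)H'\big)'+2i\tilde\kappa H'+i\tilde\kappa'H+\big(4wk_+(1+y)-\lambda\big)H=0 .
  \]
  We compare with~\eqref{eq:radial} and~\eqref{eq:gauge}, and use $4wk_+-2w\mu=2w\nu=4\omega K_c$. It follows that $\tR=e^{iwy}y^{-i\mu}H$ solves~\eqref{eq:whiting}. By Watson's lemma, $H$ has a differentiable expansion with leading term $\Gamma(1-2ik_+)(-x)^{-1+2ik_+}$. This gives the behavior at infinity.
\end{proof}

\subsection{Fluxes along rays}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
  Suppose $W=0$. We restrict $\tR$ to a ray $y=te^{i\vartheta}$, $t>0$. In this proof a dot denotes $y\partial_y=t\partial_t$. Put $g=1/(1+y)$ and $X=\sqrt{1+y}\,\tR$. By~\eqref{eq:whiting} and~\eqref{eq:adm} we have $\ddot X+\cV X=0$, where
  \[
    \cV=\mu^2+w^2y^2+\omega y\big(4K_c+(2am-a^2\sigma\omega)g\big)-A(1-g)-\tfrac14(1-g^2).
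  \]
  The flux $F=\Im(\dot X\bar X)$ satisfies
  \begin{equation}
    \label{eq:flux}
    \dot F=-(\Im\cV)|X|^2,\qquad F(0+)=-\Re\mu\,\lim_{t\to0}|X|^2 .
  \end{equation}
  The limit exists because $\Im\mu\ge0$. We distinguish three cases.

  \smallskip
  \emph{Case 1: $\Re\mu\ge0$.} Take $\vartheta=-\alpha$, so that $\omega y=|\omega|t$. Then $0\le\arg g\le\alpha$ and $|g|\le\min(1,1/t)$. Consequently $\Im g^2\ge0$, and
  \[
    0\le t^2\Im g=t^3|g|^2\sin\alpha\le t\sin\alpha,\qquad \Im(\omega g)\le2|\omega|\sin\alpha .
  \]
  We also have $\Im\mu^2\ge0$ and $A+2am|\omega|t\ge m^2+2am|\omega|t\ge-a^2|\omega|^2t^2$. Together with~\eqref{eq:imag}, these give
  \[
    \Im\cV\ge(8M^2-4Q^2-3a^2)|\omega|^2t\sin\alpha\ge0 .
  \]
  By~\eqref{eq:flux}, $F\le0$ on the whole ray. But Lemma~\ref{lem:whiting} gives $F=(|w|t+O(1))|X|^2>0$ for large $t$, a contradiction.

  \smallskip
  \emph{Case 2: $\Re\mu<0$ and $\Re K_c\le0$.} Take $\vartheta=\frac\pi2-\alpha$, so that $\omega y=i|\omega|t$. Then $\alpha-\frac\pi2\le\arg g\le0$. Hence $\Im g\le0$, $\Im g^2\le0$, $0\le\Re g\le1$, and $\Re(\omega g)\ge0$. It follows that
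  \[
    \Im\cV\le\Im\mu^2+\tfrac14\Im g^2+|\omega|t\,(4\Re K_c+2am\Re g).
  \]
  The last term is nonpositive. This is clear if $am\le0$, and if $am>0$ it follows from
  \[
    \Re K_c=M\Re\mu-Q^2\Re\omega-am\le-am .
  \]
  The first two terms are also nonpositive. The first is negative if $\alpha>0$, and the second is negative if $\alpha=0$. Thus $F$ increases strictly from $F(0+)\ge0$. But $X$ and $\dot X$ decay exponentially on this ray, so $F\to0$, a contradiction.

  \smallskip
  \emph{Case 3: $\Re\mu<0$ and $\Re K_c>0$.} Take $\vartheta=\frac12(\pi-\alpha)$, so that $\omega y^2=-|\omega|t^2$ and $\Im(\omega y)>0$. Now we use the flux $F_1=\Im\big((1+y)\dot\tR\,\overline{\tR}\big)$. As before, $F_1(0+)\ge0$ and $F_1\to0$ at infinity. With $B=\mu^2+4\omega K_c-\lambda$, equation~\eqref{eq:whiting} gives
  \[
    \dot F_1=(\Im y)|\dot\tR|^2-\Im\Big(\mu^2+By+\omega y^2\big(4K_c+D^2\omega+D^2\omega y\big)\Big)|\tR|^2 .
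  \]
  We have $\Im y>0$ and $\Im\mu^2\le0$, and the term containing $\omega y^2$ has nonpositive imaginary part. If we show that $\Im(By)\le0$, then $F_1$ is nondecreasing and nonconstant, which is again a contradiction.

  For $x\in\C$ let $L(x)=\Re x+\tan(\alpha/2)\Im x$. Then $\Im(By)=t\cos(\alpha/2)L(B)$. Write $\omega_2=\Im\omega$, $\mu=-\mu_1+2iM\omega_2$, and $n=-m$. The assumption $\Re K_c>0$ implies $an>M\mu_1$. Hence $n>\mu_1>0$, and in particular $\sigma>0$. We have
  \[
    B=\mu^2+4M\omega\mu-(4Q^2+a^2\sigma)\omega^2+2an\omega-A
  \]
  and
  \[
    L(\omega)=|\omega|,\quad L(i\omega)\le0,\quad L(\omega^2)\ge|\omega|^2-2\omega_2^2\ge-\omega_2^2,\quad L(\mu^2)\le\mu_1^2-4M^2\omega_2^2 .
  \]
  Using $A\ge n^2/\sigma$, we conclude that
  \[
    L(B)\le\mu_1^2-4M\mu_1|\omega|-\Big(\frac n{\sqrt\sigma}-a\sqrt\sigma|\omega|\Big)^2-(4M^2-4Q^2-2a^2\sigma)\omega_2^2 .
  \]
  The coefficient $4M^2-4Q^2-2a^2\sigma$ is positive. So $L(B)\le0$ if $\mu_1\le4M|\omega|$. Otherwise $n/\sqrt\sigma-a\sqrt\sigma|\omega|\ge\mu_1-M|\omega|>0$. The square is then at least $\mu_1^2-2M\mu_1|\omega|$, and again $L(B)\le0$.
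\end{proof}

\section{High frequencies}
\label{sec:high}

\begin{proposition}
  \label{prop:high}
  For every $p>0$ there is $C$ with the following property. Let $(\omega_0,m,\lambda_0)$ be real and admissible, put $N=2+|\omega_0|+|m|+\sqrt{\lambda_0}$, and suppose $|\omega_0|\ge N^{-p}$. Then $G$ and $J$ are holomorphic for $(\omega,\lambda)$ within $N^{-C}$ of $(\omega_0,\lambda_0)$, and $\|G\|+\|J\|\le N^C$ there. Moreover, $\cM\le N^C$ at $(\omega_0,\lambda_0)$.
\end{proposition}

\begin{proof}
  The triples in question with $N\le N_0$ form a compact set, on which the result follows from Theorem~\ref{thm:W}. So let $N$ be large. We work at $(\omega_0,\lambda_0)$ and drop the subscripts. By~\eqref{eq:conj} we may take $\omega>0$. Put $z_+=N^3/\omega$ and $S=S(z_-,z_+)$. We will show that
  \begin{equation}
    \label{eq:Wlower}
    |W|\ge N^{-C}e^S .
  \end{equation}
  This suffices. By Lemma~\ref{lem:ends}(2), the Cauchy data $\xi$ of $U_\infty$ at $z_+$ are holomorphic and $O(N^C)$ on a ball of radius $N^{-C}$. Cauchy's estimates and Lemma~\ref{lem:kernels} then give the bounds on $G$ and $J$. The bound on $\cM$ follows from Lemma~\ref{lem:kernels} for $z\le z_+$ and from Lemma~\ref{lem:ends}(2) for $z\ge z_+$.

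  \smallskip
  \emph{Step 1: the barrier $\{z>0:V_0>0\}$ is an interval or is empty.} With $x=r-M$, the barrier is the set of $x>D/2$ at which the quartic
  \[
    K^2-\lambda\Delta=\omega^2x^4+2\omega\mu x^3+\big(\mu^2+2\omega K(M)-\lambda\big)x^2+\cdots
  \]
  is negative. The quartic is nonnegative at $x=D/2$. If the barrier were disconnected, all four roots would be positive. Then $\mu<0$ and $\lambda<\mu^2+2\omega K(M)$. The first inequality bounds $\omega$ and $\mu$. The second, with~\eqref{eq:mbound}, then gives $\lambda\le C(1+\sqrt\lambda)$. This is impossible for large $N$.

  \smallskip
  \emph{Step 2: if $k_+\le1$ then $\lambda\ge cN^2$, and if $k_+\le0$ then $S\ge cN$.} If $k_+\le1$, then
  \[
    \omega r_+^2\le a(m-a\omega)+C\le a\sqrt\lambda+C ,
  \]
  and the first claim follows from~\eqref{eq:mbound}. If $k_+\le0$, then $\kappa$ has a zero $z_0\ge0$, and $wz_0\le|k_+|+|\mu|\le CN$. Hence $|\kappa'|\le CN$ on $[0,2z_0+1]$. For $0<\epsilon<\frac12$, on the interval $\epsilon\le(z-z_0)/(1+z_0)\le2\epsilon$ we get
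  \[
    \kappa^2\le C\epsilon^2N^2(1+z_0)^2,\qquad\lambda z(1+z)\ge c\epsilon N^2(1+z_0)^2 .
  \]
  For a small fixed $\epsilon$ we thus have $V_0\ge cN^2$ on this interval. It lies in $[z_-,z_+]$ and has $\tau$-length at least $c$, so $S\ge cN$.

  \smallskip
  \emph{Step 3: $|U_H|_{z_+}\ge N^{-C}e^S$.} If $S=0$, this follows from Lemma~\ref{lem:transfer}(1). Suppose next that $S>0$ and $|k_+|\ge N^{-2}$. Let $X$ be the solution with data $(1,0)$ at the left end of the part of the barrier in $[z_-,z_+]$. By Step 1 and Lemma~\ref{lem:transfer},
  \[
    |X|_{z_-}\le N^C,\qquad|X|_{z_+}\ge N^{-C}e^S .
  \]
  Since $[U_H,\bar U_H]=2ik_+$, the solution $X$ is a combination of $U_H$ and $\bar U_H$ with coefficients $O(N^C)$. The claim follows.

  Suppose finally that $|k_+|<N^{-2}$. By Step 2, $\lambda z_-\ge cN^{-3}$, while $\kappa(z_-)^2\le CN^{-4}$. So $z_-$ lies in the barrier. Lemma~\ref{lem:ends}(1) gives $\Re(\dot U_H/U_H)\ge cN^{-3}$ at $z_-$. The claim now follows by applying Lemma~\ref{lem:transfer} to the real solution $\Re(U_H/U_H(z_-))$.

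  \smallskip
  \emph{Step 4: proof of~\eqref{eq:Wlower}.} Let $W'=[U_H,\bar U_\infty]$. From $[U_\infty,\bar U_\infty]=-2iw$ and $[U_H,\bar U_H]=2ik_+$ we obtain
  \[
    U_H=\frac{W\bar U_\infty-W'U_\infty}{2iw},\qquad|W|^2-|W'|^2=4wk_+ .
  \]
  The first identity and Step 3 give $|W|+|W'|\ge N^{-C}e^S$. If $k_+\ge0$, then $|W'|\le|W|$, and we are done. If $k_+<0$, then $|W'|\le|W|+CN$, and the term $CN$ can be absorbed because $S\ge cN$.
\end{proof}

\section{The model at infinity}
\label{sec:low}

From now on $\ch>0$. In this section $|m|\le\ell$, $N=2\ell+2$, $\beta=\beta_\ell$, and
\begin{equation}
  \label{eq:lambda}
  |\lambda-\ell(\ell+1)|\le MN|\omega| .
\end{equation}
A superscript $0$ denotes evaluation at $\omega=0$, $\lambda=\ell(\ell+1)$. We put
\[
  \varpi=-2iw,\qquad\zeta=\varpi z,\qquad u^\dagger_{\ell m}=e^{-2i\Phi^0}u_{\ell m}.
\]

\begin{proposition}
  \label{prop:low}
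  There are $\epsilon_0,\delta,C>0$, and kernels $G^0_{\ell m}$ with $\|G^0_{\ell m}\|\le N^C$, with the following property. If $0<|\omega|\le N^{-C}$, $|\arg\varpi|<\frac\pi2+\epsilon_0$, and~\eqref{eq:lambda} holds, then $W\ne0$ and
  \[
    \big\|G-G^0_{\ell m}-\ft_{\ell m}(\omega)\,u_{\ell m}\otimes u^\dagger_{\ell m}\big\|\le N^C|\omega|^{2b+\delta},\qquad
    \big\|J-\ft^\scri_{\ell m}(\omega)\,u^\dagger_{\ell m}\big\|\le N^C|\omega|^{b-\frac12+\delta}.
  \]
  If $\omega$ and $\lambda$ are real, then also $\cM\le N^C|\omega|^{-3/4}$. The functions $\ft_{\ell m}$ and $\ft^\scri_{\ell m}$ vanish for $\ell>\ell_\ch$. For $\ell\le\ell_\ch$ they are nonzero constant multiples of
  \begin{equation}
    \label{eq:multipliers}
    \begin{aligned}
      &\frac{\Theta\varpi^{2\beta}}{1-\Theta\varpi^{2\beta}}\quad\text{and}\quad\frac{\varpi^{\beta-\frac12-i\ch}}{1-\Theta\varpi^{2\beta}}&&\text{if }\beta\ne0,\\
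      &\frac1{\log\varpi+\gamma_1}\quad\text{and}\quad\frac{\varpi^{-\frac12-i\ch}}{\log\varpi+\gamma_1}&&\text{if }\beta=0,
    \end{aligned}
  \end{equation}
  respectively. Here $\gamma_1\in\C$ depends on $\ell$ and $m$.
\end{proposition}

\subsection{The hypergeometric calculation}

Since $\kappa/(1+z)=wz+\mu+k_-/(1+z)$, we have
\begin{equation}
  \label{eq:Vzeta}
  V=\frac{\zeta^2}4-i\mu\zeta+\lambda+\frac14-\mu^2-\frac{2wk_-z+2\mu k_-+\lambda}{1+z}-\frac{k_-^2+\frac14}{(1+z)^2}.
\end{equation}
For $|z|\ge2$ and small $\omega$ this yields
\begin{equation}
  \label{eq:Vbounds}
  V=\frac{\zeta^2}4-i\mu\zeta+\beta^2+O\Big(N|\omega|+\frac{N^2}{|z|}\Big),\qquad V-V^0=O(|\zeta|+|\zeta|^2+N|\omega|).
\end{equation}
We rescale the outgoing solution by setting
\[
  \tU=\varpi^{-\frac12+i\mu}U_\infty\sim e^{-\zeta/2}\zeta^{-\frac12+i\mu},\qquad\tW=[U_H,\tU].
\]

Letting $\omega\to0$ with $\zeta$ fixed leads to $\ddot U=(\zeta^2/4+i\ch\zeta+\beta^2)U$. This is the separated form of the dilation-invariant Coulomb operator $-(\partial_t+i\ch/r)^2+\Delta_{\R^3}$. Its outgoing solution is $\Umod=\zeta^{-1/2}W_{-i\ch,\beta}(\zeta)$, where $W_{-i\ch,\beta}$ is Whittaker's function, and
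\[
  \int_0^\infty e^{-\zeta/2}\Umod(\zeta)\,\zeta^{x}\,\frac{d\zeta}\zeta=\frac{\Gamma(x+\beta)\Gamma(x-\beta)}{\Gamma(x+\frac12+i\ch)},\qquad\Re x>\Re\beta .
\]
The poles of this Mellin transform give the behavior as $\zeta\to0$; see~\cite[\S\S13.14, 13.23]{DLMF}. With
\[
  c_\pm=\frac{\Gamma(\mp2\beta)}{\Gamma(\frac12\mp\beta+i\ch)}
\]
and a constant $\gamma_0$, we have the differentiable expansions
\begin{equation}
  \label{eq:model}
  \Umod=\begin{cases}
    c_+\zeta^\beta+c_-\zeta^{-\beta}+O(|\zeta|^{1-\Re\beta}),&\Re\beta<\frac12,\ \beta\ne0,\\
    c_-\zeta^{-\beta}+O(|\zeta|^{\frac12-\beta}),&\beta\ge\frac12,\\
    -(\log\zeta+\gamma_0)/\Gamma(\frac12+i\ch)+O(|\zeta|^{1/2}),&\beta=0 .
  \end{cases}
\end{equation}

Now let $\omega\to0$ with $z$ fixed instead. Equation~\eqref{eq:gauge} with the lower signs becomes Gauss's equation, and $R_H^0=e^{-i\Phi^0}u_{\ell m}$ with $u_{\ell m}$ as in~\eqref{eq:ulm}. The point $z=\infty$ is now a regular singular point. For $\beta\ne0$ let $X_\pm=z^{\pm\beta}(1+O(z^{-1/2}))$ be the Frobenius solutions of $\ddot X=V^0X$ there. If $2\beta$ is an integer, $X_+$ may contain a logarithm at lower order. We have $[X_+,X_-]=-2\beta$. The connection formula~\cite[\S15.8(i)]{DLMF} gives
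\[
  U_H^0=h_+X_++h_-X_-,\qquad h_\pm=\frac{\Gamma(1-2ik_+^0)\,\Gamma(\pm2\beta)}{\Gamma(\frac12\pm\beta+i\ch)\,\Gamma(\frac12\pm\beta-i\nu^0)},\qquad\nu^0=-\frac{2(am+\ch M)}D .
\]
We use the formulas for $c_+$ and $h_-$ only when $\Re\beta<\frac12$, so all the coefficients we use are finite and nonzero. For such $\beta\neq0$ define
\begin{equation}
  \label{eq:Theta}
  \Theta=\frac{c_+h_-}{c_-h_+}.
\end{equation}
For $\beta=0$ we use instead $X_0=1+O(z^{-1})$ and $X_1=\log z+O(z^{-1/2})$. Then $U_H^0=h_0X_0+h_1X_1$, with
\[
  h_1=\frac{\Gamma(1-2ik_+^0)}{\Gamma(\frac12+i\ch)\Gamma(\frac12-i\nu^0)}\ne0 .
\]

\begin{lemma}
  \label{lem:Theta}
  If $\beta=i\eta$ with $\eta>0$, then $|\Theta|<e^{-\pi\eta}$.
\end{lemma}

\begin{proof}
  The identity $|\Gamma(\frac12+ix)|^2=\pi/\cosh\pi x$ gives
  \[
    |\Theta|=\frac{\cosh\pi(\ch-\eta)}{\cosh\pi(\ch+\eta)}\Big(\frac{\cosh\pi(\eta+\nu^0)}{\cosh\pi(\eta-\nu^0)}\Big)^{1/2}.
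  \]
  Since $|m|\le\ell<\ch$ and $a<M$, we have $\nu^0<0$. The second factor is therefore less than $1$. For the first factor, we have
  \[
    2\cosh\pi(\ch+\eta)-2e^{\pi\eta}\cosh\pi(\ch-\eta)=(e^{\pi\eta}-1)e^{-\pi\ch}\big(e^{2\pi\ch}-1-2\cosh\pi\eta\big).
  \]
  This is positive, because $\ch>\max(\eta,\frac12)$ implies $e^{2\pi\ch}>3e^{\pi\eta}$.
\end{proof}

Since $|\varpi^{2i\eta}|=e^{-2\eta\arg\varpi}$, we can fix $\epsilon_0\in(0,\frac\pi4)$ so that $|\Theta\varpi^{2\beta}|\le1-c$ in the sector of Proposition~\ref{prop:low}, for all $(\ell,m)$ with $\beta_\ell\in i(0,\infty)$.

\subsection{Matching at fixed angular momentum}

We first prove Proposition~\ref{prop:low} for a fixed $\ell$, allowing the constants to depend on $\ell$.

By~\eqref{eq:Vzeta} and $1/(1+z)=\varpi/(\varpi+\zeta)$, the function $V-\zeta^2/4+i\mu\zeta$ is bounded and holomorphic for $|\zeta|>\frac12$ and for $(\omega,\lambda)$ in a full neighborhood of $(0,\ell(\ell+1))$. The normalized recessive solution $\tU$, as a function of $\zeta$, is therefore holomorphic in these parameters, and its asymptotics at infinity are uniform. In particular, the Cauchy data of $\tU-\Umod$ at $z=1/|\varpi|$ are $O(|\omega|)$.

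Let $z_1=|\varpi|^{\gamma-1}$, with $0<\gamma<\min(\frac14,1-2b)$. On $[z_1,1/|\varpi|]$ the potential is bounded, and it differs from that of the model by $O(|\omega|^{1-\gamma})$. This interval has $\tau$-length $\gamma\log(1/|\varpi|)$. Gronwall's inequality therefore gives $|\tU-\Umod|_z=O(|\omega|^{1-C\gamma})$ there. We fix $\gamma$ so small that this is $O(|\omega|^{1/2})$.

Suppose $\beta\ne0$, and write $\beta'=\Re\beta$. Define functions $A_\pm(z)$ by
\[
  (\tU,\dot\tU)=A_+(X_+,\dot X_+)+A_-(X_-,\dot X_-),\qquad\text{so that}\qquad\dot A_\pm=\pm\frac{(V-V^0)\tU X_\mp}{2\beta}.
\]
At $z_1$ we have $|\zeta|=|\varpi|^\gamma$ and $z_1^{-1/2}+|\omega|^{1/2}=O(|\zeta|)$. So~\eqref{eq:model} shows that, at $z_1$ and for some $\delta>0$,
\begin{equation}
  \label{eq:Apm}
  A_-=\varpi^{-\beta}(c_-+O(|\omega|^\delta)),\qquad
  A_+=\begin{cases}\varpi^\beta(c_++O(|\omega|^\delta)),&\beta'<\frac12,\\ O(|\omega|^{1-\gamma-\beta}),&\beta\ge\frac12 .\end{cases}
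\end{equation}
It also shows that $|A_-|+z^{2\beta'}|A_+|\le C|\omega|^{-\beta'}$ at $z_1$. Since $|V-V^0|\le C|\omega|z$ on $[z_*,z_1]$, Gronwall's inequality extends this last bound to all of $[z_*,z_1]$. On that interval we then have
\[
  |\tU|\le C|\zeta|^{-\beta'},\qquad|\dot A_-|\le C|\omega|^{1-\beta'}z,\qquad|\dot A_+|\le C|\omega|^{1-\beta'}z^{1-2\beta'} .
\]
Integrating in $\tau$, we find that~\eqref{eq:Apm} also holds at $z_*$. From now on $A_\pm$ denote the values at $z_*$.

Let $X_\pm^\omega$ solve~\eqref{eq:U} with the same Cauchy data at $z_*$ as $X_\pm$. These solutions and $U_H$ are holomorphic in $(\omega,\lambda)$ across $\omega=0$. Hence $U_H=h_+^\omega X_+^\omega+h_-^\omega X_-^\omega$ with $h_\pm^\omega=h_\pm+O(|\omega|)$. Comparing coefficients gives
\begin{equation}
  \label{eq:rankone}
  \tW=-2\beta(h_+^\omega A_--h_-^\omega A_+),\qquad
  \frac{\tU}{\tW}=\frac{X_-^\omega}{[U_H,X_-^\omega]}+\frac{A_+}{h_+^\omega\tW}\,U_H .
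\end{equation}
By~\eqref{eq:Apm} and our choice of $\epsilon_0$, we have $|\tW|\ge c|\omega|^{-\beta'}$. The first term in the second identity contributes to $G$ a kernel that is holomorphic across $\omega=0$, hence of the form $G^0_{\ell m}+O(|\omega|)$. Thus, in the norms of Section~\ref{sec:equation},
\[
  G=G^0_{\ell m}+\frac{A_+}{h_+^\omega\tW}\big(u_{\ell m}\otimes u^\dagger_{\ell m}+O(|\omega|)\big)+O(|\omega|),\qquad
  J=\frac{\varpi^{-\frac12+i\mu}}{\tW}\big(u^\dagger_{\ell m}+O(|\omega|)\big).
\]
Note that $\varpi^{i\mu}=\varpi^{-i\ch}(1+O(|\omega|^{1/2}))$. If $\ell>\ell_\ch$, then $\beta>b$, and
\[
  G-G^0_{\ell m}=O\big(|\omega|^{\min(2\beta,1-\gamma)}\big),\qquad J=O\big(|\omega|^{\beta-\frac12}\big),
\]
as required. If $\ell\le\ell_\ch$, then $\beta'=b$ and
\[
  \tW=-2\beta h_+c_-\varpi^{-\beta}\big(1-\Theta\varpi^{2\beta}+O(|\omega|^\delta)\big).
\]
This gives the first line of~\eqref{eq:multipliers}, with constants $-1/(2\beta h_+h_-)$ and $-1/(2\beta h_+c_-)$.

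Suppose now that $\beta=0$. We expand $\tU$ in the basis $X_0,X_1$, for which $[X_0,X_1]=1$. At $z_1$, formula~\eqref{eq:model} gives
\[
  (A_0,A_1)=-\frac{(\log\varpi+\gamma_0,\ 1)}{\Gamma(\frac12+i\ch)}+O(|\omega|^\delta).
\]
On $[z_*,z_1]$ the pair $(A_0,A_1)$ solves a linear system whose coefficients are $O(|\omega|z\log^2z)$. These have integral $O(|\omega|^{\gamma/2})$, so the same formula holds at $z_*$ after decreasing $\delta$. In place of~\eqref{eq:rankone} we get
\[
  \tW=h_0^\omega A_1-h_1^\omega A_0=\frac{h_1(\log\varpi+\gamma_1)}{\Gamma(\frac12+i\ch)}+O(|\omega|^\delta),\qquad
  \frac{\tU}{\tW}=\frac{X_0^\omega}{[U_H,X_0^\omega]}+\frac{A_1}{h_1^\omega\tW}U_H ,
\]
where $\gamma_1=\gamma_0-h_0/h_1$. This gives the second line of~\eqref{eq:multipliers}.

Finally, let $\omega$ be real and $z\ge z_*$. We have shown that $|\tU|\le C|\zeta|^{-\beta'}\log(1/|\omega|)$ for $|\zeta|\le1$, and $|\tU|\le C|\zeta|^{-1/2}$ for $|\zeta|\ge1$. Since $|\tW|\ge c|\omega|^{-\beta'}$, it follows that $\cM\le C|\omega|^{-3/4}$.

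\subsection{Large angular momentum}

To finish the proof of Proposition~\ref{prop:low} we need uniform estimates for large $\ell$. Then $\beta$ is real and comparable to $N$. Put $z_+=N^2$ and $z_2=1/|\varpi|$. We will compare the Cauchy data of $\tU$ and $X_-$ at $z_+$, and then apply Lemma~\ref{lem:kernels}.

Consider first the complex ray on which $\zeta\ge1$. Let $\varphi=e^{-\zeta/2}\zeta^{-\frac12-\Im\mu}$. By~\eqref{eq:Vbounds},
\[
  \Re V\ge\tfrac14\zeta^2+\zeta\Im\mu+(\tfrac12+\Im\mu)^2=\ddot\varphi/\varphi>0 .
\]
Thus $|\tU|^2$ is convex in $\log\zeta$. It tends to $0$, so it is positive and decreasing. We also have $\partial_\tau^2|\tU|\ge\Re V\,|\tU|$. Hence $[\varphi,|\tU|]$ is nondecreasing with limit $0$, and so $|\tU|/\varphi$ decreases to its limit $1$. We conclude that
\begin{equation}
  \label{eq:atone}
  |\tU|\ge e^{-1/2}\quad\text{and}\quad\Re\big(\dot\tU\,\overline{\tU}\big)\le0\qquad\text{at }\zeta=1 .
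\end{equation}

Next follow the arc $|\zeta|=1$ to the point $z=z_2$, and then the real axis down to $z_+$. Along this path $\Re\tau$ is nonincreasing, and $\int|V-\beta^2|\,|d\tau|\le C$ by~\eqref{eq:Vbounds}. The functions $E_\pm=\frac12\zeta^\beta(\tU\pm\dot\tU/\beta)$ satisfy
\[
  \dot E_-=-\frac{V-\beta^2}{2\beta}(E_++E_-),\qquad\dot E_+=2\beta E_++\frac{V-\beta^2}{2\beta}(E_++E_-).
\]
Let $E_0$ be the value of $E_-$ at $\zeta=1$. By~\eqref{eq:atone}, $|E_0|\ge c$, and $|E_+|\le|E_0|$ at that point. Gronwall's inequality gives, along the path,
\[
  E_-=E_0(1+O(1/N)),\qquad|E_+|\le|E_0|\big(|\zeta|^{2\beta}+C/N\big).
\]
Therefore
\begin{equation}
  \label{eq:largeU}
  |\tU|+|\dot\tU|/\beta\le C|E_0|(z_2/z)^\beta\ \text{ on }[z_+,z_2],\qquad|\tU(z_+)|\ge\tfrac12|E_0|(z_2/z_+)^\beta .
\end{equation}

Since $\int_{z_+}^\infty|V^0-\beta^2|\,d\tau\le C$, the Volterra equation for $X_-$ shows that $X_-$ is real and that, for $z\ge z_+$, both $X_-$ and $-\dot X_-/\beta$ equal $z^{-\beta}(1+O(1/N))$. We integrate $\partial_\tau[\tU,X_-]=(V^0-V)\tU X_-$ over $[z_+,z_2]$, where $|V-V^0|\le C|\omega|z$, and divide by $\tU(z_+)X_-(z_+)$. By~\eqref{eq:largeU},
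\begin{equation}
  \label{eq:logder}
  \Big|\frac{\dot\tU}{\tU}-\frac{\dot X_-}{X_-}\Big|(z_+)\le C\big(N(z_+/z_2)^{2\beta}+|\omega|z_+\big)\le CN^3|\omega| .
\end{equation}

We now check the hypothesis of Lemma~\ref{lem:kernels} at $(0,m,\ell(\ell+1))$ for the solution $X=X_-/X_-(z_+)$. The numerator $\lambda z(1+z)-(k_+-\ch z)^2$ of $V_0$ is convex, nonpositive at $0$, and positive at $z_+$. So the barrier is a half-line containing $z_+$. As $X\dot X<0$ at $z_+$, Lemma~\ref{lem:transfer} gives $|X|_{z_-}\ge N^{-C}e^S$. It remains to see that
\[
  |X|_{z_-}\le N^C|[U_H^0,X]| .
\]
The numbers $k_+^0=-(am+\ch r_+)/D$ form a discrete set, so either $|k_+^0|\ge c$ or $k_+^0=0$. In the first case we expand the real solution $X$ in the basis $U_H^0,\bar U_H^0$. Both coefficients have modulus $|[U_H^0,X]|/(2|k_+^0|)$, which gives the inequality. In the second case $V_0>0$ for all $z>0$, so $X>0>\dot X$ at $z_-$. Lemma~\ref{lem:ends}(1) gives $U_H^0\ge c$ and $\dot U_H^0\ge cN^{-3}$ there. The two terms of the Wronskian then have the same sign, and the inequality follows again.

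Apply Lemma~\ref{lem:kernels} with $\xi=(1,\dot\tU(z_+)/\tU(z_+))$. We have $G=G_\xi$ and $J=J_\xi/U_\infty(z_+)$. By~\eqref{eq:lambda}, \eqref{eq:largeU}, \eqref{eq:logder}, and Cauchy's estimates,
\[
  \|G-G^0_{\ell m}\|\le N^C|\omega|,\qquad\|J\|\le N^C|\omega|^{-1/2}(z_+/z_2)^\beta\le N^C|\omega|^{1/2},
\]
where $G^0_{\ell m}$ is the value of $G_\xi$ at the center. These bounds suffice, since $b<\frac12$.

To bound $\cM$, it is enough by Lemma~\ref{lem:kernels} to show that, for real parameters and $z\ge z_+$,
\[
  \sqrt z\,|\tU(z)|\le N^C|\omega|^{-1/2}|\tU(z_+)| .
\]
On $[z_+,z_2]$ this follows from~\eqref{eq:largeU}. For $z\ge N^3/|\omega|$ it follows from Lemma~\ref{lem:ends}(2). The remaining interval has $\tau$-length at most $C\log N$, and $-N^C\le V_0\le N^2$ on it. Lemma~\ref{lem:transfer}(1) gives $|\tU|\le N^{CN}$ there. By~\eqref{eq:largeU}, this is at most $|\tU(z_+)|$ once $|\omega|\le N^{-C'}$ with $C'$ large. This completes the proof of Proposition~\ref{prop:low}.\qed

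\section{The forward solution}
\label{sec:forward}

Let $\hat f(\omega,z)=\int e^{i\omega v}f_*\,dv$, and let $\hat f_m$ be its azimuthal components. For real $\omega\neq0$ the operator $\Lambda_m(\omega)$ is self-adjoint. Substituting it for $\lambda$, we define
\begin{align*}
  \Psi(\omega,z)&=\sum_m\int G\big(z,z';\omega,m,\Lambda_m(\omega)\big)\hat f_m(\omega,z')\,dz',\\
  \Psi^\scri(\omega)&=\sum_m\int J\big(z';\omega,m,\Lambda_m(\omega)\big)\hat f_m(\omega,z')\,dz' .
\end{align*}
We also set
\begin{equation}
  \label{eq:I}
  I_{\ell m}[f]=\int_{\sph}\int_0^\infty\int_\R f_*\,u^\dagger_{\ell m}\,\overline{Y_{\ell m}}\,dv\,dz\,\sin\theta\,d\theta\,d\phi_* .
\end{equation}
The estimates in the next two lemmas are uniform in $0\le z\le z_*$ and in the angles.

\begin{lemma}
  \label{lem:away}
  On $\{|\omega|\ge\epsilon\}$, for any $\epsilon>0$, the functions $\Psi$ and $\Psi^\scri$ are smooth in $\omega$ and decay rapidly together with all their $\omega$-derivatives.
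\end{lemma}

\begin{proof}
  Fix $\omega_0$ and $m$, and put $N_0=2+|\omega_0|+|m|$. The lowest eigenvalue $\lambda_1$ of $\Lambda_m(\omega_0)$ is $O(N_0^2)$. For real $\omega$, every $\lambda$ above the lowest eigenvalue of $\Lambda_m(\omega)$ is admissible, and $\|\partial_\omega\Lambda_m\|\le CN_0$ near $\omega_0$. By Proposition~\ref{prop:high} we can choose $\epsilon_1=N_0^{-C}$, and an interval around $\omega_0$, on which the following hold. The spectrum of $\Lambda=\Lambda_m(\omega)$ lies in $[\lambda_1-\epsilon_1,\infty)$, the kernel $G$ is smooth for $\lambda\ge\lambda_1-2\epsilon_1$, and each of its $(\omega,\lambda)$-derivatives is bounded by a power of $N_0+\lambda$.

  Cut $G$ off between $\lambda_1-2\epsilon_1$ and $\lambda_1-\epsilon_1$. Given $j$, choose $k$ so large that $g=(1+\lambda)^{-k}G$ and its first $j$ derivatives in $\omega$ have $H^{j+1}(\R_\lambda)$ norms at most $N_0^{C_j}(z')^{-1/2}$. Then
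  \[
    G(\Lambda)=(1+\Lambda)^{-1}\Big(\frac1{2\pi}\int\hat g(\omega,y)e^{iy\Lambda}\,dy\Big)(1+\Lambda)^{k+1},
  \]
  where $\hat g=\int e^{-iy\lambda}g\,d\lambda$. Duhamel's formula gives $\|\partial_\omega^je^{iy\Lambda}\|\le C_jN_0^j(1+|y|)^j$. The operator $(1+\Lambda)^{-1}$ and its $\omega$-derivatives map $L^2(\sph)$ to $H^2(\sph)\subset C(\sph)$ with norms polynomial in $N_0$. Finally, $\hat f_m$ and its $\omega$-derivatives are $O(N_0^{-\infty})$ in every Sobolev norm. This proves the claim for $\Psi$. The proof for $\Psi^\scri$ is the same.
\end{proof}

\begin{lemma}
  \label{lem:near}
  There are $\delta>0$ and a function $\Psi^0$, independent of $\omega$, such that for small real $\omega\ne0$,
  \begin{align*}
    \Psi&=\Psi^0+\sum_{\ell\le\ell_\ch}\sum_{|m|\le\ell}I_{\ell m}[f]\,\ft_{\ell m}\,u_{\ell m}Y_{\ell m}+O_*(|\omega|^{2b+\delta}),\\
    \Psi^\scri&=\sum_{\ell\le\ell_\ch}\sum_{|m|\le\ell}I_{\ell m}[f]\,\ft^\scri_{\ell m}\,Y_{\ell m}+O_*(|\omega|^{b-\frac12+\delta}).
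  \end{align*}
\end{lemma}

\begin{proof}
  The operator $\Lambda_m(\omega)+2am\omega$ differs from $-\Delta_{\sph}$ by an operator of norm at most $a^2|\omega|^2$. On a complex disc about $0$ that does not depend on $(\ell,m)$, the operator $\Lambda_m(\omega)$ therefore has simple holomorphic eigenvalues $\lambda_{\ell m}(\omega)$. They satisfy~\eqref{eq:lambda}, and the eigenprojections are uniformly bounded. Let $f_{\ell m}(\omega)$ be the corresponding components of $\hat f_m(\omega)$. They are holomorphic on the disc. Applying powers of $\Lambda_m(\omega)+2am\omega$ and using elliptic regularity, we see that they are uniformly $O(N^{-\infty})$, where $N=2\ell+2$.

  Decrease $\delta$ so that $2b+\delta<1$, and consider
  \[
    \int\Big(G\big(\omega,m,\lambda_{\ell m}(\omega)\big)f_{\ell m}(\omega)-\big(G^0_{\ell m}+\ft_{\ell m}(\omega)\,u_{\ell m}\otimes u^\dagger_{\ell m}\big)f_{\ell m}(0)\Big)\,dz' .
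  \]
  This expression is $O_*(|\omega|^{2b+\delta})$, with constants that are $O(N^{-\infty})$. For $|\omega|\le\frac12N^{-C}$ this follows from Proposition~\ref{prop:low} and Cauchy's estimates in the sector. For $|\omega|\ge\frac12N^{-C}$ it follows from Proposition~\ref{prop:high} with $p$ large, since powers of $1/|\omega|$ are then bounded by powers of $N$. Summing over $(\ell,m)$ gives the first formula. The second is proved in the same way.
\end{proof}

\begin{proposition}
  \label{prop:rep}
  The forward solution is given by $\psi_*(v,z,\cdot)=\check\Psi(v,z)$. Its radiation field exists, and $\cR[\psi](s,\cdot)=D^{1+i\ch}(\Psi^\scri)^\vee(s)$.
\end{proposition}

\begin{proof}
  Since $z_*$ can be taken arbitrarily large, the two lemmas show that $\check\Psi$ is defined and continuous for all $z\ge0$. By construction, $e^{i\ch r_\flat}\check\Psi$ solves $P\psi=f$ in the sense of distributions. We must show that it vanishes for $t<t_0$. It suffices to do this for one value of $m$.

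  Let $\Pi_n$ be the projection onto the span of the $Y_{\ell m}$ with $\ell\le n$. Define $\Psi_n$ like the $m$-th term of $\Psi$, using the matrix $\Lambda^{(n)}=\Pi_n\Lambda_m(\omega)\Pi_n$ and the source $\Pi_n\hat f_m$. The eigenvalues of $\Lambda^{(n)}$ lie in the numerical range of $\Lambda_m(\omega)$. By Theorem~\ref{thm:W} and the holomorphic functional calculus, $\Psi_n(\omega,z)$ is holomorphic near $\{\Im\omega\ge0\}\setminus\{0\}$, locally uniformly in $z>0$. For small $\omega$ the eigenvalues are simple and satisfy~\eqref{eq:lambda}, and the eigenprojections are bounded. So Proposition~\ref{prop:low} shows that $\Psi_n$ stays bounded as $\omega\to0$ in the closed upper half-plane.

  For $\Im\omega>0$, the function $R=e^{-i\Phi}\Psi_n$ solves~\eqref{eq:radial} with $\lambda$ replaced by $\Lambda^{(n)}$ and with right side $F=e^{-i\Phi}\Pi_n\hat f_m$. Here $F$ is the Fourier transform in $t$ of the projected source, so $\|F\|_{L^2}\le Ce^{-t_0\Im\omega}$. Both $R$ and $zR'$ are $O(z^{\Im k_+})$ at $0$ and decay exponentially at infinity. We pair the equation with $\omega R$, integrate by parts, and take imaginary parts:
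  \begin{multline*}
    \Im\int\bar\omega F\bar R=\Im\omega\int\Big(z(1+z)|R'|^2+|\nabla_{\sph}R|^2\\
    +\Big(\frac{|\omega|^2(r^2+a^2)^2-(am+\ch r)^2}{\Delta}-a^2|\omega|^2\sin^2\theta\Big)|R|^2\Big).
  \end{multline*}
  The integrals are over $(0,\infty)_z\times\sph$. Since $\Delta\le r^2+a^2$, the coefficient of $|R|^2$ is at least $c|\omega|^2$ when $|\omega|\ge C_m$. Altogether, $e^{-it_0\omega}R$ is holomorphic in the upper half-plane with values in $L^2_{\mathrm{loc}}$, and it is $O(1+1/\Im\omega)$ there. By the Paley--Wiener--Schwartz theorem, the inverse Fourier transform of the boundary value of $R$ is supported in $\{t\ge t_0\}$.

  Now let $\omega\ne0$ be real and let $n\to\infty$. The matrices $\Lambda^{(n)}$ are restrictions of the self-adjoint operators $-\Delta_{\sph}-2am\omega+a^2\omega^2\Pi_n\sin^2\theta\,\Pi_n$, which converge to $\Lambda_m(\omega)$ in the strong resolvent sense. For each $k$,
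  \[
    (1+\Lambda^{(n)})^k\Pi_n\hat f_m\to(1+\Lambda_m)^k\hat f_m\quad\text{in }L^2(\sph),
  \]
  with rapid decay in $\omega$ uniformly in $n$. By Propositions~\ref{prop:high} and~\ref{prop:low}, for large $k$ the norm of $(1+\lambda)^{-k}G$ at the eigenvalues of $\Lambda^{(n)}$ is at most $(2+|\omega|)^C$, uniformly in $n$. Hence $\Psi_n$ converges in $L^2(\sph)$ to the $m$-th term of $\Psi$, with a majorant that is integrable in $\omega$. The support property passes to the limit, and the first claim follows.

  For $z>z_*$ the formula for $\psi$ reads
  \[
    \psi(t,r,\cdot)=\frac1{2\pi}\int e^{-i\omega t}\sum_m\int R_\infty(z;\Lambda_m)\,J(z';\Lambda_m)\hat f_m(\omega,z')\,dz'\,d\omega .
  \]
  Put $t=s+r_*$, multiply by $z^{1+i\ch}$, and let $z\to\infty$. The bounds on $\cM$ in Propositions~\ref{prop:high} and~\ref{prop:low} allow us to use dominated convergence, both in $\omega$ and in the eigenfunction expansion. The second claim now follows from~\eqref{eq:limit}.
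\end{proof}

\section{Characterization of the tails}
\label{sec:tails}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
  Let $\chi$ be a cutoff to a small neighborhood of $\omega=0$. By Lemma~\ref{lem:away}, the functions $(1-\chi)\Psi$ and $(1-\chi)\Psi^\scri$ have rapidly decaying inverse Fourier transforms, and so does $\chi\Psi^0$. By Lemma~\ref{lem:fourier}(1), the remainders in Lemma~\ref{lem:near} contribute $O(v^{-1-2b-\delta})$ and $O(s^{-\frac12-b-\delta})$. In view of Proposition~\ref{prop:rep}, it remains to transform $\chi$ times the functions~\eqref{eq:multipliers}. Recall that $\varpi=2D(-i\omega)$.

  If $0<\beta<\frac12$, these functions are
  \[
    \Theta\varpi^{2\beta}+O_*(|\omega|^{4\beta})\qquad\text{and}\qquad\varpi^{\beta-\frac12-i\ch}+O_*(|\omega|^{3\beta-\frac12}).
  \]
  Lemma~\ref{lem:fourier} gives case (1), after we decrease $\delta$. The constants are nonzero because $\Gamma(-2\beta)$ and $\Gamma(\frac12+i\ch-\beta)$ are finite.

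  If $\beta=0$, we use
  \[
    \frac1{\log\varpi+\gamma_1}=-\int_0^1(e^{\gamma_1}\varpi)^y\,dy+O_*(|\omega|),
  \]
  where the power means $e^{y(\log\varpi+\gamma_1)}$. Up to nonzero constant factors and acceptable errors, the two profiles are then
  \[
    \frac1v\int_0^1\frac{e^{\gamma_1y}(2D/v)^y}{\Gamma(-y)}\,dy\qquad\text{and}\qquad
    s^{-\frac12+i\ch}\int_0^1\frac{e^{\gamma_1y}(2D/s)^y}{\Gamma(\frac12+i\ch-y)}\,dy .
  \]
  Since $1/\Gamma(-y)=-y+O(y^2)$, Watson's lemma gives case (2).

  If $\beta=i\eta$, we expand~\eqref{eq:multipliers} in geometric series. By Lemma~\ref{lem:Theta}, $|\Theta\varpi^{2\beta}|\le|\Theta|e^{\pi\eta}<1$ for all real $\omega\neq0$. So the series converge as tempered distributions, and Lemma~\ref{lem:fourier}(2) allows us to remove the cutoff. Transforming term by term gives the series in case (3). By Stirling's formula, the reciprocal Gamma factors are $O((1+n)^{1/2}e^{\pi n\eta})$. Lemma~\ref{lem:Theta} therefore also gives absolute and uniform convergence.
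\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
  We may assume $\ch>0$. The existence of $\cR[\psi]$ is part of Proposition~\ref{prop:rep}, and the upper bounds follow from Theorem~\ref{thm:tails}. Suppose that $I_{00}[f]\ne0$, which excludes a subspace of codimension one. Project the two expansions onto $Y_{00}$, and evaluate the first at $r=r_+$, where $u_{00}=1$. If $\ch\le\frac12$, this shows at once that the rates are attained. If $\ch>\frac12$, the two series in case (3) are continuous periodic functions of $\log v$ and $\log s$. Their first Fourier coefficients are nonzero, so they do not tend to zero. The rates are therefore attained along sequences tending to infinity.
\end{proof}

\end{document}
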